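# Asymptotic stability of solitary waves for the cubic Dirac equation in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the massive cubic Dirac equation, or Soler model, in two space dimensions. We prove that its solitary waves are orbitally and asymptotically stable for all frequencies near the mass, apart from a sequence tending to the mass. The perturbations are arbitrary small functions in $H^3$, with no symmetry and no spatial weight. The nonrelativistic limit of these waves is the Townes soliton, which is unstable by blow-up. The relativistic correction creates an internal mode whose Fermi golden rule has arbitrarily high order, and we prove this rule rather than assume it.

## 1. Introduction

**Model problem.** The Soler model [So] in $\mathbb R^{1+2}$ is the equation
$$i\gamma^\mu\partial_\mu\psi+m\psi=(\psi^*\gamma^0\psi)\psi,\qquad \psi(t,x)\in\mathbb C^2 .$$
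Let $m>0$. After rescaling, complex conjugation, a unitary change of basis and possibly a reflection, it becomes
$$i\partial_t\psi=D\psi-\mathcal N(\psi),\qquad \psi(0)=\psi_0. \tag{1.1}$$
Here $D=-i\alpha\cdot\nabla+\beta$, $\mathcal N(\psi)=(\psi^*\beta\psi)\beta\psi$, and $\alpha=(\sigma_1,\sigma_2)$, $\beta=\sigma_3$ are the Pauli matrices.

The equation is invariant under translations and under the Lorentz boosts
$$(\mathcal B_v\psi)(t,x)=\frac{1+\gamma+\gamma v\cdot\alpha}{\sqrt{2(1+\gamma)}}\,\psi\big(\gamma(t-v\cdot x),\,x_\perp+\gamma(x_\parallel-vt)\big),\qquad \gamma=(1-|v|^2)^{-1/2}.$$
It also has an $SU(1,1)$ symmetry [Ga]. With $\mathcal C\psi=\sigma_1\overline\psi$, this group consists of the maps $g_be^{-i\theta}$, where $g_b=\sqrt{1+|b|^2}+b\,\mathcal C$ and $b\in\mathbb C$.

For $\omega<1$ close to $1$ there are solitary waves $e^{-i\omega t}\phi_\omega$ (see [BC1] and Section 2.3), with
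$$\phi_\omega(x)\approx\sqrt{1-\omega}\,\big(Q(\epsilon x),0\big),\qquad \epsilon=\sqrt{1-\omega^2}.$$
The function $Q$ is the Townes soliton, the positive radial solution of $\Delta Q-Q+Q^3=0$. We write $\phi_{\omega,v}=\mathcal B_v[e^{-i\omega t}\phi_\omega]|_{t=0}$.

Solutions near zero are well understood. Bournaveas–Candy [BoCa] and Bejenaru–Herr [BH] proved scattering for small data at the critical regularity. Dong and Li [DL] obtained global existence uniformly in the mass, with pointwise decay and a rate of scattering. Classes of large solutions that also scatter were found in [DLZ, CHN].

Much less is known near a solitary wave. The energy is unbounded above and below even at fixed charge, so the variational proof of stability is not available. In two dimensions, Boussaïd and Comech [BC2] proved spectral stability for $\omega$ near $1$, and the computations in [CK] indicate stability over a wide range of frequencies. Nonlinear stability is known for the integrable massive Thirring model on the line [PS]. For the Soler model it was obtained in dimensions three [BCu] and one [CPS], for other nonlinearities, under spectral hypotheses and for symmetric perturbations; [BCu] also assumes a Fermi golden rule. We know of no earlier nonlinear stability result for a solitary wave of (1.1).

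**Main results.**

**Theorem 1.1 (Global existence and orbital stability).** *There exist $\omega_*\in(0,1)$ and a set $\mathcal E\subset(\omega_*,1)$, with no accumulation point other than $1$, such that the following holds. For each $\omega_0\in(\omega_*,1)\setminus\mathcal E$ there are $\delta_0,C>0$ such that, if*
$$\delta:=\|\psi_0-\phi_{\omega_0}\|_{H^3(\mathbb R^2)}\le\delta_0,$$
*then (1.1) has a unique solution $\psi\in C([0,\infty);H^3)$. Moreover, for some $C^1$ functions $\theta(t)$ and $y(t)$,*
$$\sup_{t\ge0}\big\|\psi(t)-e^{-i\theta(t)}\phi_{\omega_0}(\cdot-y(t))\big\|_{H^3}\le C\delta .$$

**Theorem 1.2 (Asymptotic stability and scattering).** *In the setting of Theorem 1.1 there are $\omega_+,v_+,b_+$ and $\psi_+\in H^3$, with $|\omega_+-\omega_0|+|v_+|+|b_+|+\|\psi_+\|_{H^3}\le C\delta$, such that*
$$\lim_{t\to\infty}\big\|\psi(t)-g_{b_+}e^{-i\theta(t)}\phi_{\omega_+,v_+}(\cdot-y(t))-e^{-itD}\psi_+\big\|_{H^3}=0 .$$
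*In addition, $\dot\theta\to\omega_+\sqrt{1-|v_+|^2}$ and $\dot y\to v_+$.*

**Remark.** The factor $g_{b_+}$ cannot be dropped, since $g_be^{-i\omega t}\phi_\omega$ is an exact solution.

The linearization at $\phi_\omega$ has an internal mode of frequency $\lambda_\omega\sim(1-\omega)^{3/2}$, while its continuous spectrum starts at $1-\omega$. Let $N$ be the least integer with $N\lambda_\omega>1-\omega$, so that $N\to\infty$ as $\omega\to1$. The mode loses energy through its $N$-th harmonic, at a rate $\Gamma(\omega)$ defined in (3.3).

**Theorem 1.3 (Fermi golden rule).** *There is a set $\mathcal E\subset(\omega_*,1)$, with no accumulation point other than $1$, outside of which $(1-\omega)/\lambda_\omega$ is not an integer and $\Gamma(\omega)>0$.*

**Remark.** We make no claim for $\omega_0\in\mathcal E$. The proofs use one numerically assisted result: the two-dimensional Spectral Property of Merle and Raphaël [MR], established in [FMR] and stated in Section 2.2.

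**Strategy of proof.** We follow the scheme of nonlinear radiation damping [BP, SW, GS], with a refined profile in the sense of Cuccagna and Maeda [CM]. There are three obstacles.

The first is the Fermi golden rule. Analyticity in a parameter has been used to verify it at a fixed low order, for instance in [KKS]. Here we fix $N$ and continue the radiation amplitude around the threshold, all the way to $\omega=1$. In that limit the mode degenerates into a phase rotation, and the amplitude is explicit.

The second is the motion of the soliton. In three dimensions one treats it as a perturbation, using integrable local decay [Be]. In the plane the decay is only $t^{-1}$. The usual substitute is local smoothing around a fixed centre [Mi], but such estimates fail along rough paths (compare [MS]). We show that the velocity has small total variation, and that for such paths the divergent part of the kernel is coercive (Lemma 4.1).

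The third is a loss of derivatives in the cubic term. We remove it with a bilinear identity for the charge, of the kind used by Planchon and Vega [PV].

**Outline.** Section 2 contains the spectral theory, and Section 3 proves Theorem 1.3. Section 4 gives the dispersive estimates. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

## 2. Preliminaries

### 2.1. Notations

We write $(f,g)=\int f^*g\,dx$ and $\langle f,g\rangle=\operatorname{Re}(f,g)$. Equation (1.1) reads $i\partial_t\psi=E'(\psi)$, and it conserves
$$E=\tfrac12\langle D\psi,\psi\rangle-\tfrac14\!\int(\psi^*\beta\psi)^2,\quad \mathcal Q=\tfrac12\|\psi\|_2^2,\quad P=\tfrac12\langle-i\nabla\psi,\psi\rangle,\quad \Lambda=\int\psi_1\psi_2 .$$
Our weighted norms are
$$\|f\|_{H^s_\pm}=\|\langle\epsilon x\rangle^{\pm10}\langle\nabla\rangle^sf\|_2,\qquad L^2_\pm=H^0_\pm .$$
In the rescaled variables of Section 2.3 the weight is $\langle x\rangle^{\pm10}$. In mixed norms the time norm comes first. We put $\Pi_\pm=\frac12(1\pm D\langle\nabla\rangle^{-1})$ and $\partial_\pm=\partial_1\pm i\partial_2$.

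Let $r(\kappa)=(-\Delta+\kappa^2)^{-1}$ for $\operatorname{Re}\kappa\ge0$, regarded as an operator $L^2_+\to L^2_-$. We use the following standard facts [Ag, JN].

- $r(\kappa)$ is compact and $C^2$ for $\kappa\ne0$. For $|\kappa|\ge1$ and $j\le2$, we have $|\kappa|\|\partial_\kappa^jr\|+\|\partial_\kappa^j\nabla r\|\lesssim1$.
- Near $0$, $r(\kappa)f=-\frac{\log\kappa}{2\pi}\int f+r_1(\kappa)f$, where $r_1$ and $\nabla r$ are continuous up to $\kappa=0$.
- If $\kappa\neq 0$ is imaginary and $\operatorname{Im}(f,r(\kappa)f)=0$, then $r(\kappa)f\in H^2$.

### 2.2. The limiting Schrödinger operators

Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Put $Q_1=(1+x\cdot\nabla)Q$ and $Q_2=(1+x\cdot\nabla)Q_1$. Then $L_+Q_1=-2Q$ and $L_-(x_jQ)=-2\partial_jQ$.

By [W2, Kw], $L_-\ge0$ with kernel $\mathbb CQ$, the kernel of $L_+$ is spanned by the $\partial_jQ$, and $L_+\ge0$ on $Q^\perp$. Moreover, $\tau=0$ has algebraic multiplicity $8$ for the system
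$$L_+a=\tau b,\qquad L_-b=\tau a. \tag{2.1}$$

**Spectral Property** [MR, FMR]. *There is $c>0$ such that, for real $a,b\in H^1$ with $a\perp Q,Q_1,x_jQ$ and $b\perp Q_1,Q_2,\partial_jQ$,*
$$H(a,b):=\int|\nabla a|^2+|\nabla b|^2+Q\,(x\cdot\nabla Q)(3a^2+b^2)\ \ge\ c\int|\nabla a|^2+|\nabla b|^2 .$$

By logarithmic cutoffs, this extends to bounded functions with gradient in $L^2$.

**Lemma 2.1.** *Let $\tau\neq0$.*

(i) *System (2.1) has no nonzero $H^2$ solution, and no nonzero bounded solution if $\tau=\pm1$.*

(ii) *The equation $L_-b=\tau b$ has no nonzero $H^2$ solution, and no nonzero bounded solution if $\tau=1$.*

*Proof.* (i) The argument is that of Z. Li [Li]. We repeat it in order to include all bounded threshold solutions.

Pairing (2.1) with $Q,Q_1,\partial_jQ,x_jQ$ gives $a\perp Q,x_jQ$ and $b\perp Q_1,\partial_jQ$. For a nonzero $H^2$ solution, $\tau(b,a)=(b,L_-b)>0$ and $\tau(a,b)=(a,L_+a)\ge0$. Multiplying these shows that $\tau$ is real, so we may take $a,b$ real. For a bounded threshold solution, $a-\tau b$ decays exponentially and $|\nabla a|+|\nabla b|=O(|x|^{-2})$.

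In both cases, pair the two equations with cutoff versions of $(1+x\cdot\nabla)a$ and $(1+x\cdot\nabla)b$, and add. This gives $H(a,b)=0$.

Put $n=\|Q_1\|_2^2$, and define $c_1,c_2$ by $\langle a,Q_1\rangle=c_1n$ and $\langle b,Q_2\rangle=-c_2n$. The pair $(a-c_1Q_1,\,b-c_2Q)$ satisfies all the orthogonality conditions. Polarizing the same computation, we find
$$H(a-c_1Q_1,b-c_2Q)=-2c_1\big(c_1-\tfrac\tau2c_2\big)n+2c_1^2n-\tau c_1c_2n=0 .$$
So both functions are constant, and they vanish by orthogonality. Then (2.1) gives $a=b=0$.

(ii) Kato's theorem excludes $\tau>1$, so let $0<\tau\le1$. If $b$ has zero angular means, then $\int_0^{2\pi}|b|^2d\vartheta\le\frac12\|\nabla b\|_2^2$ on every circle. Hence $\int Q^2|b|^2\le\frac{\|Q\|_2^2}{4\pi}\|\nabla b\|_2^2$. Testing the sharp Gagliardo–Nirenberg inequality [W1] with a Gaussian gives $\|Q\|_2^2<4\pi$. So there is no nonradial solution.

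Next let $u$ be the radial solution of $\Delta u+Q^2u=0$ with $u(0)=1$. The function $g=-u'/(rQ^2)$ satisfies $g(0)=\frac12$ and
$$(r^3Q^2g')'=r^3\,(2Q'^2-2Q^2+Q^4)\,g .$$
The bracket has derivative $-4Q'^2/r$ and tends to $0$, so it is positive. Therefore $g\ge\frac12$, and $u$ has at most one zero. By Sturm's theorem, $0$ is the only radial eigenvalue below $1$. Finally, if $u$ were bounded, then $r^2Q^2g=|ru'|\lesssim\int_r^\infty sQ^2ds\lesssim rQ^2$ for large $r$, which contradicts $g\ge\frac12$. ∎

### 2.3. Solitary waves and the internal mode

Set $\mu=\frac{1-\omega}{1+\omega}$, $M=\operatorname{diag}(1,\mu)$ and $B=M\beta$. The substitution
$$\psi=\sqrt{1-\omega}\,e^{-i\omega t}M^{1/2}\,\Psi\big((1-\omega)t,\epsilon x\big) \tag{2.2}$$
turns (1.1) into $iM\partial_t\Psi=D\Psi-(\Psi^*B\Psi)B\Psi$, which is polynomial in $\mu$. We have
$$(D-\tau M)^{-1}=\begin{pmatrix}1+\mu\tau&-i\partial_-\\-i\partial_+&\tau-1\end{pmatrix}r(\kappa),\qquad \kappa(\tau)^2=(1-\tau)(1+\mu\tau). \tag{2.3}$$

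We identify a radial vector $a=(a_1,a_2)$ with the spinor $(a_1,ia_2e^{i\vartheta})$. On such vectors $D$ acts as the real operator $\mathsf Da=(a_1+a_2'+a_2/r,\,-a_1'-a_2)$. Let $Y_\sigma$ be the space of radial vectors whose spinor lies in $e^{-\sigma\langle x\rangle}H^2$.

At $\mu=0$, the equation
$$\mathsf DU-(U\cdot BU)BU=\Omega MU$$
has the solution $U=(kQ(kr),-k^2Q'(kr))$, where $k=\sqrt{1-\Omega}$. Since $L_+$ is invertible on radial functions, the implicit function theorem gives an analytic family $U(\mu,\Omega)\in Y_{9/10}$ near $(0,0)$. It is bounded in the Schwartz class by elliptic regularity. From now on $U=U(\mu,0)$, and this defines $\phi_\omega$ through (2.2). Put
$$\mathsf L_-=\mathsf D-(U\cdot BU)B,\qquad \mathsf L_+=\mathsf L_--2BU\otimes BU .$$
At $\mu=0$, eliminating the second component reduces $\mathsf L_\pm$ to $L_\pm$. Hence, for small $(\mu,\ell)$ and given $f,g\in H^1$, the problem
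$$\mathsf L_+a-\ell Mb=f,\qquad \mathsf L_-b-Ma=g+\sigma MU,\qquad \langle b,MU\rangle=0 \tag{2.4}$$
has a unique solution $(a,b,\sigma)\in H^2\times H^2\times\mathbb R$, analytic in $(\mu,\ell)$. Let $d(\mu,\ell)$ be the value of $\sigma$ for $(f,g)=(MU,0)$.

**Lemma 2.2.** *There are $c_1,c_2>0$ such that $d(\mu,\ell)=c_1\mu-c_2\ell+O(\mu^2+\ell^2)$. Thus $d(\mu,\lambda^2)=0$ defines $\mu$ as an analytic function of $\lambda^2$. For small $\lambda>0$, the vectors $\chi_1^\pm=\pm U+\lambda a\pm\lambda^2b$ satisfy*
$$\mathsf L_-\chi_1^\pm-\big(BU\cdot(\chi_1^++\chi_1^-)\big)BU=\pm\lambda M\chi_1^\pm,\qquad \langle\chi_1^+,M\chi_1^+\rangle>\langle\chi_1^-,M\chi_1^-\rangle .$$

*Proof.* Let $q(\mu,\Omega)=\langle U(\mu,\Omega),MU(\mu,\Omega)\rangle$, so that $q(0,\Omega)=\|Q\|_2^2$. The action
$$s=\tfrac12\langle\mathsf DU,U\rangle-\tfrac14\int(U\cdot BU)^2-\tfrac\Omega2q$$
of this family satisfies $\partial_\Omega s=-q/2$ and
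$$\partial_\mu s|_{\mu=0}=\tfrac12(1-\Omega)^2\!\int Q^2|\nabla Q|^2-\tfrac12\Omega(1-\Omega)\!\int|\nabla Q|^2 .$$
Therefore $\partial_\mu\partial_\Omega q(0,0)=-2\int(1+Q^2)|\nabla Q|^2$.

Since $\mathsf L_-U=0$ and $\mathsf L_+\partial_\Omega U=MU$, (2.4) gives
$$qd=-\langle a,MU\rangle=-\tfrac12\partial_\Omega q-\ell\langle b,M\partial_\Omega U\rangle .$$
At $(0,0)$ the last pairing equals $\langle b,\mathsf L_-b\rangle=\langle b_1,L_-b_1\rangle>0$. This proves the expansion. The eigenvalue equation follows by substitution, and the difference of the two quadratic forms is $4\lambda^3\langle b,\mathsf L_-b\rangle>0$. ∎

We put $\lambda_\omega=(1-\omega)\lambda$, and write $\xi^\pm$ for the spinors corresponding to $\chi^\pm_1$ in the original variables.

### 2.4. The linearized operator

Write $V=-\mathcal N'(\phi_\omega)$, $\boldsymbol\eta=(\eta,\overline\eta)$ and $\Sigma=\operatorname{diag}(I_2,-I_2)$. The linearized equation is $i\Sigma\partial_t\boldsymbol\eta=\mathbf L\boldsymbol\eta$, where
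$$\mathbf L=\operatorname{diag}(D-\omega,\overline D-\omega)+\mathbf V$$
and $\mathbf V$ is the Hermitian matrix with $\mathbf V\boldsymbol\eta=(V\eta,\overline{V\eta})$. Put $\mathbf R(\tau)=(\mathbf L-\tau\Sigma)^{-1}$, and let $\mathbf R_0$ be the same operator without $\mathbf V$.

Let $\mathcal T$ be the complex span of the vectors $(\zeta,\overline\zeta)$, where $\zeta$ is one of
$$i\phi_\omega,\quad\partial_j\phi_\omega,\quad\partial_\omega\phi_\omega,\quad\partial_{v_j}\phi_{\omega,v}|_{v=0},\quad\xi^++\xi^-,\quad i(\xi^+-\xi^-),\quad\mathcal C\phi_\omega,\quad i\,\mathcal C\phi_\omega .$$
The operator $\Sigma\mathbf L$ annihilates the first three of these ten vectors, and maps the next three to nonzero multiples of them. It has the eigenvalues $\pm\lambda_\omega$ and $\pm2\omega$ on the remaining two pairs. In particular $\dim\mathcal T=10$.

**Proposition 2.3.** *The following holds for $\omega$ close to $1$.*

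(i) *The form $(\cdot,\Sigma\,\cdot)$ is nondegenerate on $\mathcal T$. We write $\mathbf P$ for the $\Sigma$-orthogonal projection onto $\mathcal T$.*

(ii) *The spectrum of $\Sigma\mathbf L$ is real. In $|\tau|<1-\omega$ it consists of $0$ and the simple eigenvalues $\pm\lambda_\omega$.*

(iii) $\sup_{\operatorname{Im}\tau>0}\|(1-\mathbf P)\mathbf R(\tau)\|_{L^2_+\to L^2_-}<\infty$.

(iv) *For $1-\omega<\tau<1$, the operator $1+\mathbf V\mathbf R_0(\tau+i0)$ is invertible on $L^2_+$, and $\mathbf R(\tau+i0)$ is continuous in $\tau$.*

*Proof.* Rescale $t$ and $x$ as in (2.2), using $M^{1/2}\Psi$ as the unknown. The eigenvalues $\pm2\omega$ become $\pm\tau_*$, with $\tau_*=\mu^{-1}-1$. The two blocks of $\mathbf R_0$ are $G(\tau)$ and $\overline{G(-\overline\tau)}$, where
$$G(\tau)=\begin{pmatrix}1+\mu\tau&-i\sqrt\mu\,\partial_-\\-i\sqrt\mu\,\partial_+&\mu(\tau-1)\end{pmatrix}r(\kappa).$$
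Since $|1+\mu\tau|+\mu|\tau-1|\lesssim1+\sqrt\mu|\kappa|$, we get
$$\|G\|\lesssim|\kappa|^{-1}+\sqrt\mu\qquad\text{for }|\kappa|\ge1. \tag{2.5}$$
As $\mu\to0$, $\mathbf V$ converges as an operator $L^2_-\to L^2_+$. The limit is the potential of (2.1) on the two upper components, and is $+Q^2$ on each lower component. Fix a small $\rho>0$.

*Step 1: away from $0$ and $\pm\tau_*$.* We claim that
$$\|\mathbf u\|_{L^2_-}\lesssim\|(\mathbf L-\tau\Sigma)\mathbf u\|_{L^2_+}$$
for $\mathbf u\in H^1$, uniformly for small $\mu$ and for $\operatorname{Im}\tau>0$ at distance at least $\rho$ from these three points.

Otherwise there are $\mu_n\to0$, $\tau_n$ and normalized $\mathbf u_n=\mathbf R_0(\tau_n)\mathbf h_n$ with $\mathbf h_n+\mathbf V\mathbf u_n\to0$ in $L^2_+$. By (2.5), along a subsequence either $\tau_n$ converges or one of $\tau_n\pm\tau_*$ does. The limit is not $0$.

In the first case the lower components of $\mathbf u_n$ tend to $0$. By compactness, the upper ones converge to $(u,w)\ne0$, and $(u+w,u-w)$ solves (2.1). In the second case only one lower component survives, and its limit solves $L_-b=\tau b$ with $\tau\neq0$.

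We check that Lemma 2.1 applies to the limit. If every limiting $\kappa$ has positive real part, the solution is in $H^2$. The same holds if one $\kappa\neq 0$ is imaginary, because the symmetry of $\mathbf V$ gives $\operatorname{Im}(h,r(\kappa)h)=0$ in that component. If $\kappa_n\to0$, then $\log\kappa_n\int h_n$ is bounded. The limit is then $c+r_1(0)h$ with $\int h=0$, which is bounded. Each case contradicts Lemma 2.1.

The claim and the Fredholm alternative give the required bounds on $\mathbf R$ in this region. Since $(1+\mathbf V\mathbf R_0)^{-1}=1-\mathbf V\mathbf R$, they also give (iv).

*Step 2: near $0$.* On $|\tau|=\rho$, $\mathbf R$ converges in norm on $L^2$ to the resolvent of (2.1), extended by zero. So the Riesz projection of the disc has rank $8$. Its range is therefore spanned by the first eight vectors above. The projection is $\Sigma$-self-adjoint, so $(\cdot,\Sigma\,\cdot)$ is nondegenerate on its range. The eigenvectors $(\mathcal C\phi_\omega,0)$ and $(0,\overline{\mathcal C\phi_\omega})$ are $\Sigma$-orthogonal to this range and to each other, and are not isotropic. This proves (i), and (ii) and (iii) in the disc.

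*Step 3: near $-\tau_*$.* Put $\zeta=\tau+\tau_*$. On the half-disc $|\zeta|\le\rho$, $\operatorname{Im}\zeta\ge0$, the operator $1+\mathbf R_0\mathbf V$ converges in $C^2$ as $\mu\to0$. The limit is $1-(-\Delta+1+\zeta)^{-1}Q^2$ on one lower component and the identity on the others. Its inverse has a simple pole of rank one at $\zeta=0$.

For small $\rho$ and $\mu$, the Schur complement formula gives
$$(1+\mathbf R_0\mathbf V)^{-1}=A_1+A_2/d_\mu .$$
Here $A_1,A_2$ and the scalar $d_\mu$ are $C^2$ in $\zeta$, $A_2$ has rank one, and $d_\mu'$ stays close to a nonzero constant. The eigenvector $\mathbf e=(\mathcal C\phi_\omega,0)$ forces $d_\mu(0)=0$. Hence $\mathbf R=\zeta^{-1}A+O(1)$ with $\operatorname{rank}A\le1$.

Since $\mathbf R\Sigma\mathbf e=-\zeta^{-1}\mathbf e$, the range of $A$ is $\mathbb C\mathbf e$. So $(1-\mathbf P)\mathbf R$ is bounded in the half-disc. The point $+\tau_*$ and the lower half-plane are handled by symmetry. ∎

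## 3. Proof of Theorem 1.3

We use $\lambda$ as the parameter. Choose $\omega_*$ so that it corresponds to $\lambda=1/(N_0-1)$ with $N_0$ large, and fix $N\ge N_0$.

### 3.1. The radiation amplitude

Consider formal series $\chi^\pm=U+\sum_{n\ge1}\chi_n^\pm z^n$, with $\chi_1^\pm$ from Lemma 2.2, that solve
$$\pm\lambda Mz\partial_z\chi^\pm=\mathsf D\chi^\pm-(\chi^-\cdot B\chi^+)B\chi^\pm. \tag{3.1}$$
Let $h_n=(h_n^+,h_n^-)$ be the coefficient of $z^n$ in the cubic terms. Then $h_n=\mathsf W\chi_n+F_n$. The matrix $\mathsf W$ is quadratic in $U$, and $F_n$ depends only on the $\chi_k$ with $k<n$. With $\mathsf R_n=\operatorname{diag}\big((\mathsf D-n\lambda M)^{-1},(\mathsf D+n\lambda M)^{-1}\big)$, (3.1) becomes
$$\chi_n=\mathsf R_nh_n,\qquad h_n=(1-\mathsf W\mathsf R_n)^{-1}F_n\qquad(n\ge2). \tag{3.2}$$

The kernel of $r(\kappa)$ is $\frac1{2\pi}K_0(\kappa|x-x'|)$. So (2.3) defines a compact operator $Y_{3/2}\to Y_\sigma$, analytic in the parameters, whenever $\kappa\ne0$ and $-1\le\sigma<\min(\operatorname{Re}\kappa,\frac32)$. In particular, $\mathsf W\mathsf R_n$ is compact on $Y_{3/2}$ as long as $\operatorname{Re}\kappa>-\frac1{10}$.

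Let $0<\lambda<1/(N-1)$. For $2\le n<N$, the operator $1-\mathsf W\mathsf R_n$ is invertible by Proposition 2.3(ii). By induction on $n<N$, the following hold analytically in $\lambda$:
$$h_n\in Y_{3/2},\qquad \chi_n^-\in Y_{9/10},\qquad \chi_n^+\in Y_0,\qquad \chi_n^+\in Y_{3/5}\ \text{ if }n\le N/2 .$$
Indeed, $\kappa(-n\lambda)\ge1$, and $\kappa(n\lambda)>\frac35$ for $n\le N/2$. In a product $\chi_i^-\chi_j^+\chi_k^+$ with $i+j+k\le N$, one of $j,k$ is at most $N/2$, so the product lies in $Y_{3/2}$. So do the products $\chi_i^-\chi_j^+\chi_k^-$. The same reasoning gives $F_N\in Y_{3/2}$.

For $\lambda\in J_N:=\big(\frac1N,\frac1{N-1}\big)$, let $\mathbf F=(F^+,\overline{F^-})$ be $F_N$ written in the original variables. We define
$$\Gamma(\omega)=\operatorname{Im}\big(\mathbf F,\mathbf R(N\lambda_\omega+i0)\mathbf F\big). \tag{3.3}$$

On $J_N$ we use the outgoing branch $\kappa(N\lambda)=-i|\kappa|$ in (3.2), which Proposition 2.3(iv) allows. Put
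$$c_N(\lambda)=\int h_N^+\cdot e\,dx,\qquad e=\big((1+\mu N\lambda)I_0(\kappa r),\,-\kappa I_1(\kappa r)\big),\quad\kappa=\kappa(N\lambda).$$
The vector $e$ is entire in $\kappa^2$ and solves $(\mathsf D-N\lambda M)e=0$.

Since $\mathbf V$ is Hermitian, $\Gamma=\operatorname{Im}(\mathbf h,\mathbf R_0\mathbf h)\ge0$, where $\mathbf h$ corresponds to $h_N$. Only the first block contributes. If $\Gamma=0$, then $h_N^+$ is orthogonal to all plane waves of the resonant energy, and hence to their superposition $e$. So
$$\lambda\in J_N,\quad c_N(\lambda)\neq0\quad\Longrightarrow\quad\Gamma>0. \tag{3.4}$$

### 3.2. The nonrelativistic limit

**Lemma 3.1.** $\displaystyle\lim_{\lambda\to0^+}c_N(\lambda)=\frac1{N!}\int Q^3I_0(|x|)\,dx>0$.

*Proof.* Put $\chi^\pm=e^{\pm\Theta}(a\pm\lambda b)$, where $\lambda z\partial_z\Theta=\Omega$ and $\Theta(0)=0$. With $S=a\cdot Ba-\lambda^2b\cdot Bb$, (3.1) is equivalent to
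$$(\mathsf D-SB-\Omega M)a=\lambda^2Mz\partial_zb,\qquad(\mathsf D-SB-\Omega M)b=Mz\partial_za. \tag{3.5}$$
We look for $a=U+\sum a_nz^n$, $b=\sum b_nz^n$ and $\Omega=z+\sum_{n\ge2}\Omega_nz^n$, with $\langle b_n,MU\rangle=0$. We claim that every coefficient is analytic at $\mu=0$, with values in $H^2$ or $\mathbb R$.

At order $n$, the pair $(a_n,b_n/n)$ must solve (2.4) with $\ell=n^2\lambda^2$, $\sigma=0$ and data $(\Omega_nMU+f_n,\,g_n)$. Here $f_n,g_n$ are polynomials in $\mu$, $\lambda^2$ and the earlier coefficients. For $n=1$ they vanish, and Lemma 2.2 gives the solution. For $n\ge2$ the condition $\sigma=0$ reads
$$d(\mu,n^2\lambda^2)\,\Omega_n+\sigma_n(\mu)=0,$$
where $\sigma_n$ is analytic by induction. The factor $d(\mu,n^2\lambda^2)=c_1(1-n^2)\mu+O(\mu^2)$ has a simple zero at $\mu=0$. So it suffices to show that $\sigma_n(0)=0$.

At $\mu=\lambda=0$, system (3.5) has a normalized formal solution for *every* series $\Omega(z)$ without constant term. Indeed, take $a=U(0,\Omega(z))$. The second equation is then solvable because $q(0,\Omega)$ does not depend on $\Omega$. Apply this to $\Omega(z)=\sum_{k<n}\Omega_k|_{\mu=0}\,z^k$. By uniqueness in (2.4), the coefficients of order less than $n$ are the ones already constructed. The equation of order $n$ then gives $\sigma_n(0)=0$, which proves the claim.

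Now replace $z$ by $\lambda z$. The coefficient of $z$ in $\chi^\pm$ becomes $\chi_1^\pm$, so by uniqueness we recover the series (3.2) up to order $N$. Coefficient by coefficient,
$$\Theta(\lambda z)\to z,\qquad \chi^\pm\to e^{\pm z}U(0,0)\quad\text{in }H^2 .$$
Hence $h_N^+\to(Q^3/N!,\,0)$ in $H^2$.

The identities $h_n=\mathsf W\chi_n+F_n$ and $\chi_n=\mathsf R_nh_n$ show inductively that $h_n$ stays bounded in $Y_{3/2}$ and $\chi_n$ in $Y_{9/10}$. Since $\kappa\to1$, we may pass to the limit in $c_N$. ∎

*Proof of Theorem 1.3.* Join $(0,\frac1N)$ to $J_N$ by a small half-circle above $\lambda=\frac1N$. Along it, $\kappa(N\lambda)$ continues analytically from the positive branch to the outgoing branch, while $F_N$ is analytic.

By the analytic Fredholm theorem, $c_N$ is meromorphic in a connected neighbourhood of this path. By Lemma 3.1 it is not identically zero. So its zeros in $J_N$ are isolated.

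It remains to exclude accumulation at an endpoint $1/n$, where $n\in\{N-1,N\}$. Write $\kappa=\kappa(n\lambda)$. Then
$$K_0(\kappa r)=-I_0(\kappa r)\log\kappa+(\text{a function entire in }\kappa^2),$$
and the kernel $I_0(\kappa|x-x'|)$ has rank one on each angular mode. So $\mathsf R_n$, as a map $Y_{3/2}\to Y_{-1/10}$, is an analytic operator plus $\log\kappa$ times an analytic operator of finite rank.

When $n=N-1$, the vector $\chi_{N-1}$ enters $F_N$ only multiplied by two factors in $Y_{9/10}$. So the weight $Y_{-1/10}$ is enough. By the analytic Fredholm theorem and Cramer's rule, $c_N$ is a rational function of $\log|\lambda-\frac1n|$ near the endpoint, with coefficients meromorphic in $\lambda$. A nonzero polynomial of this kind has a single dominant term as $\lambda\to\frac1n$, so it has no zeros nearby.

Thus $c_N$ has finitely many zeros in $J_N$. Let $\mathcal E$ correspond to these zeros and to the points $\lambda=1/N$, for all $N\ge N_0$. The theorem follows from (3.4). ∎

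## 4. Dispersive estimates along a moving centre

Throughout this section $T<\infty$, time norms are taken over $[0,T]$, and constants are independent of $T$. We are given $C^1$ functions $\theta,v$, and a path $y$ with $\dot y=v$, such that
$$\sup_{[0,T]}\big(|v|+|\dot\theta-\omega|\big)+\int_0^T|\dot v|\,dt\le\nu\ll1. \tag{4.1}$$
Extend $v$ as a constant for $t>T$. For $s<t$, put
$$\bar v=\frac{y(t)-y(s)}{t-s},\qquad \mathsf m(s,t)=\int_s^t\big(|\dot v|+\nu e^{-t'}\big)\,dt'\le2\nu .$$

We often use Hilbert's inequality: the kernel $1_{s<t_0<t}/(t-s)$ has norm $\pi$ on $L^2$. Integrating in $t_0$ gives
$$\text{the kernel }1_{s<t}\,\mathsf m(s,t)/(t-s)\text{ has norm at most }2\pi\nu. \tag{4.2}$$

### 4.1. Coercivity of the threshold kernel

Define $k(t)=(1-e^{-t})/t$ and
$$\Phi(t,s)=\int_s^t\sqrt{1-|v|^2}\,dt'-(t-s)\sqrt{1-|\bar v|^2},\qquad \mathcal Kf(t)=\int_0^tk(t-s)e^{i\Phi(t,s)}f(s)\,ds .$$
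Taylor's formula gives $|\partial_t\Phi|+|\partial_s\Phi|\lesssim\mathsf m(s,t)^2$.

Let $\mathcal K_0$ be the same operator with $\Phi=0$, and let $S_L=(1+L\partial_t)^{-1}$ be the causal inverse. Then $\mathcal K_0=\int_1^\infty S_L\,\frac{dL}L$, with symbol $\log(1+i/\tau)$.

Partition $[0,\infty)$ into consecutive *cells* $I_j$ with $|I_j|\,\mathsf m(I_j)^2=1$. Each has length at least $(2\nu)^{-2}$. For $f\in L^2(0,T)$, put $f_j=1_{I_j}f$ and
$$\Xi(L)=\sum_j\|S_Lf_j\|_{L^2(\mathbb R)}^2,\qquad \|f\|_*^2=\|f\|_2^2+\int_1^\infty\Xi(L)\,\frac{dL}L .$$

**Lemma 4.1.**

(i) $|(f,\mathcal Kf)|\lesssim\|f\|_*^2\lesssim\|f\|_2^2+|(f,\mathcal Kf)|$.

(ii) *For any family of disjoint intervals $J$, $\sum_J\|1_Jf\|_*^2\lesssim\|f\|_*^2$.*

(iii) *For $2\le L\le(2\nu)^{-2}$, $\|S_Lf\|_2^2\lesssim\|f\|_*^2/\log L$.*

*Proof.* (i) On $I_j\times I_j$ we have $|k(e^{i\Phi}-1)|\lesssim\mathsf m(I_j)^2=|I_j|^{-1}$. So the diagonal pairs of cells contribute $\int_1^\infty\Xi\,\frac{dL}L+O(\|f\|_2^2)$ to $(f,\mathcal Kf)$. Adjacent cells contribute $O(\|f\|_2^2)$, by Hilbert's inequality. It suffices to show that the remaining pairs contribute at most
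$$\frac\pi{3.6}\int_1^\infty\Xi\,\frac{dL}L+C\|f\|_2^2 \tag{4.3}$$
in absolute value, because $\pi<3.6$.

For $t\in I_j$, put $x(t)=\sum_{l<j}(\mathsf m(I_l)+\mathsf m(I_{l+1}))$, and let $d=x(t)-x(s)$. Suppose that $s<t$ lie in distinct, nonadjacent cells. Then $\mathsf m(s,t)\le d$, and these two cells and all cells between them have length at least $d^{-2}$. In particular $t-s\ge d^{-2}$. So the first derivatives of $ke^{i\Phi}$ are $O(d^2/(t-s))$.

For $p>0$ we have
$$\iint_{s<t}\frac{pd\,e^{-pd}}{t-s}\,|f(t)||f(s)|\,ds\,dt\le\frac\pi2\|f\|_2^2. \tag{4.4}$$
To see this, write
$$d\,e^{-pd}=\int_{x(s)}^{x(t)}e^{-p(x(t)-\sigma)}e^{-p(\sigma-x(s))}\,d\sigma .$$
Apply Hilbert's inequality for each $\sigma$, and then Cauchy–Schwarz in $\sigma$.

Insert $1=\int_0^\infty pd\,e^{-pd}\,\frac{dp}p$ into the nonadjacent part of the kernel, and call the pieces $\mathcal K^p$. Since $d\le4\nu$, the range $p\le1$ contributes $O(\|f\|_2^2)$ by (4.4).

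For $p\ge1$, let $L=p^{1.9}$ and $L'=p^{1.8}$. Divide each cell of length at least $L$ into equal intervals with lengths in $[L,2L]$. Let $\mathbb E$ average over these intervals, and set $\mathbb Ef=0$ on shorter cells. The kernel of $\mathcal K^p-\mathbb E\mathcal K^p\mathbb E$ is bounded by
$$C\,pd\,e^{-pd}\,\frac{Ld^2}{t-s}\lesssim p^{-0.1}\,\frac{pd\,e^{-pd/2}}{t-s}.$$
If $Ld^2\le1$, this follows from the derivative bound, since both cells then have length at least $L$. If $Ld^2>1$, it follows from $k\le1/(t-s)$ and $t-s\ge d^{-2}$.

Next write $f_j=g+L'g'$ with $g=S_{L'}f_j$. The trace inequality on each averaging interval gives $\|\mathbb E(1_{I_j}L'g')\|_2\lesssim(L'/L)^{1/2}\|f_j\|_2$. Hence
$$\|\mathbb Ef\|_2\le\Xi(L')^{1/2}+Cp^{-0.05}\|f\|_2 .$$
By (4.4),
$$|(f,\mathcal K^pf)|\le\frac\pi2\,\Xi(p^{1.8})+Cp^{-0.05}\|f\|_2^2 .$$
Integrating against $dp/p$ gives (4.3).

(ii) Let $A_Lg(t)=L^{-1}\int_{t-L}^tg$. By Plancherel's theorem, replacing $S_L$ by $A_L$ gives an equivalent norm. Let $J=[a,b]$. Then $A_L(1_Jg)=A_Lg$ on $[a+L,b]$. The rest of its support lies in $[a,a+L]\cup[b,b+L]$. There it is bounded by $L^{-1}$ times the integral of $|g|$ over the part of $J$ within distance $L$ of an endpoint. Hardy's inequality then gives
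$$\int_1^\infty\|A_L(1_Jg)\|_2^2\,\frac{dL}L\lesssim\int_J\Big(|g|^2+\int_1^\infty|A_Lg|^2\,\frac{dL}L\Big)dt .$$
Take $g=f_j$, and sum over $J$ and $j$.

(iii) Beyond $I_j$, the function $S_Lf_j$ decays like $e^{-t/L}$, and all cells have length at least $L$. Hence $\|S_Lf\|_2^2\lesssim\Xi(L)$. Since $\Xi$ is decreasing, $\Xi(L)\log L\le\|f\|_*^2$. ∎

### 4.2. Strichartz estimates and comparison with a fixed centre

For a function $u$, write $\eta(t,x)=e^{i\theta(t)}u(t,x+y(t))$. We consider
$$i\partial_t\eta=(D-\dot\theta+iv\cdot\nabla)\eta+h+F, \tag{4.5}$$
where $h$ is a localized source. The operators $\Pi_\pm$ are bounded on $H^s_\pm$. By projecting, and conjugating the $\Pi_-$ part, we may replace $D$ by the scalar operator $\langle\nabla\rangle$. The conjugation changes the signs of $\theta$ and $\omega$, which plays no role.

For $\theta=0$ the propagator is $\mathcal U(t,s)=e^{(t-s)(\bar v\cdot\nabla-i\langle\nabla\rangle)}$. Its phase has a single critical point, at $\xi=\bar v/\sqrt{1-|\bar v|^2}$, and its gradient is bounded below away from that point. Put $e_v(x)=\gamma e^{i\gamma v\cdot x}$. Stationary phase near the critical point, and two integrations by parts elsewhere, give
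$$\mathcal U(t,s)=\frac{k(t-s)}{2\pi i}\,e^{-i(t-s)\sqrt{1-|\bar v|^2}}\,e_{\bar v}\,(e_{\bar v},\cdot)+\mathcal W(t-s,\bar v),\qquad \|\mathcal W\|_{L^2_+\to L^2_-}\lesssim\langle t-s\rangle^{-2}.$$
Replace the two factors $e_{\bar v}$ by $e_{v(t)}$ and $e_{v(s)}$. The error is $O(\mathsf m(s,t)/(t-s))$, which (4.2) controls. With $\sigma(t)=\int_0^t\sqrt{1-|v|^2}$, we obtain
$$-i\int_0^t\mathcal U(t,s)h(s)\,ds=\mathcal Sh-\frac{e^{-i\sigma}}{2\pi}(\mathcal Kf)\,e_{v(t)},\qquad f=e^{i\sigma}(e_v,h). \tag{4.6}$$
Here $\mathcal S:L^2L^2_+\to L^2L^2_-$ is bounded, and it differs by $O(\nu)$ from the operator with kernel $-i\mathcal W$.

From now on $u_k$, for $k=1,2,4,\dots$, denotes the inhomogeneous Littlewood–Paley pieces of $u$.

**Proposition 4.2.** *Let $\eta$ solve (4.5). Then $\sup_kk^{8/5}\|u_k\|_{L^{7/3}L^{14}}$ and the $2$-variation of $t\mapsto e^{itD}u(t)$ in $H^{5/2}$ are bounded by a constant times*
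$$\|u(0)\|_{H^{5/2}}+\|F\|_{L^1H^{5/2}}+\|h\|_{L^2H^3_+}+\|\eta\|_{L^2H^3_-}.$$

*Proof.* Absorb $\theta$ into the sources and apply $\langle\nabla\rangle^{5/2}$, so that we work in $L^2$. By (4.6) and Lemma 4.1(i), every interval $J$ satisfies
$$\Big\|\int_J\mathcal U(0,s)h\,ds\Big\|_2^2=2\operatorname{Re}\iint_{s<t,\ s,t\in J}(h(t),\mathcal U(t,s)h(s))\lesssim\|h\|^2_{L^2(J)L^2_+}+\|1_Jf\|_*^2. \tag{4.7}$$
Pair Duhamel's formula for $\eta$ with $h$. Use (4.6) for the term generated by $h$. For the other two terms use (4.7) and Lemma 4.1(ii). By Lemma 4.1(i),
$$\|f\|_*^2\lesssim\|h\|_{L^2L^2_+}\big(\|h\|_{L^2L^2_+}+\|\eta\|_{L^2L^2_-}\big)+\big(\|h\|_{L^2L^2_+}+\|f\|_*\big)\big(\|u(0)\|_2+\|F\|_{L^1L^2}\big).$$
This bounds $\|f\|_*$. Then (4.7) and Lemma 4.1(ii) bound the $2$-variation.

Free waves satisfy $\|e^{-itD}g\|_{L^{7/3}L^{14}}\lesssim\|g\|_{H^{6/7}}$. This estimate transfers to $u$ by the embedding $V^2\subset U^{7/3}$ of [HHK]. Finally, $\frac52-\frac67>\frac85$. ∎

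**Proposition 4.3.** *Let $\eta$ solve (4.5) with $F=0$ and $\eta(0)=0$. Then there are $\eta',h'$ with*
$$i\partial_t\eta'=(D-\omega)\eta'+h',\qquad\eta'(0)=0,$$
*such that*
$$\|\eta'-\eta\|_{L^2L^2_-}+\|h'-h\|_{L^2L^2_+}\le o(1)\big(\|\eta\|_{L^2L^2_-}+\|h\|_{L^2H^1_+}\big).$$
*Here $o(1)\to0$ as $\nu\to0$, uniformly in $T$ and in the path.*

*Proof.* It suffices to treat the scalar equation and to apply $\Pi_\pm$ to the result. Let $\mathcal B$ denote the bracket on the right. Put
$$\Theta=\theta-\sigma-(\omega-1)t,\qquad f=e^{-i(\omega-1)t}(e_v,h),\qquad c=e^{i\Theta}\mathcal K(e^{-i\Theta}f).$$
Then $|\dot\Theta|\lesssim\nu$, and (4.6) gives
$$\eta=e^{i\theta}\mathcal S(e^{-i\theta}h)-\frac{e^{i(\omega-1)t}}{2\pi}\,c\,e_v .$$
In particular $\|f\|_2+\|c\|_2\lesssim\mathcal B$. By dominated convergence, the first term differs by $o(1)\mathcal B$ in $L^2L^2_-$ from the corresponding term for $v=0$, $\theta=\omega t$. The $H^1_+$ norm of $h$ is used here to control small translations.

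The symbol of $\mathcal K_0$ has nonnegative real part, so $(1+\mathcal K_0)^{-1}$ is a causal contraction. Put $f'=(1+\mathcal K_0)^{-1}(f+c)$, so that $\mathcal K_0f'-c=f-f'$. Fix a test function $\varphi$ with $\int\varphi=1$, and set
$$h'=h+\big(e^{i(\omega-1)t}f'-(1,h)\big)\varphi .$$
By (4.6) for the fixed centre, the proposition follows once $\|f'-f\|_2=o(1)\mathcal B$.

Since $c-\mathcal K_0f$ vanishes at $t=0$,
$$f'-f=(1+\mathcal K_0)^{-1}S_L(f+c)-S_Lf+L\,S_L(1+\mathcal K_0)^{-1}\partial_t(c-\mathcal K_0f).$$
We estimate the three terms.

- The norm of $(1+\mathcal K_0)^{-1}S_L$ tends to $0$ as $L\to\infty$, because $\log(1+i/\tau)$ diverges at $\tau=0$.
- Lemma 4.1, applied to $e^{-i\Theta}f$, gives $\|S_Lf\|_2\lesssim\big((\log L)^{-1/2}+L\nu\big)\mathcal B$.
- The derivative $\partial_t(c-\mathcal K_0f)$ equals $i\dot\Theta c$ plus an integral operator applied to $f$. Its kernel is bounded by $C|k'(t-s)|\min(1,\nu(t-s))+C\nu\,\mathsf m(s,t)/(t-s)$. By (4.2), the derivative is $o(1)\mathcal B$ in $L^2$.

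Choose $L$ large first, and then $\nu$ small. ∎

### 4.3. High frequencies and the cubic term

Let $u\in C([0,T];H^3)$, with $\tilde F=i\partial_tu-Du\in L^1H^3$. Define
$$n_k^2=\|u_k\|_{L^\infty L^2}^2+\sup_{a\in\mathbb R^2}\langle a\rangle^{-10}\iint|u_k(t,x+a)||\tilde F_k(t,x)|\,dx\,dt,$$
$$\|u\|_X^2=\sum_kk^6n_k^2+\sup_k\big(k^{8/5}\|u_k\|_{L^{7/3}L^{14}}\big)^2 .$$
Since $n_k\lesssim\|u_k(0)\|_2+\|\tilde F_k\|_{L^1L^2}$, this quantity is finite and continuous in $T$.

**Lemma 4.4.** *There are absolute constants $k_0,C$ such that, for $k\ge k_0l$,*
$$\|\eta_k\|^2_{L^2L^2_-}\le C\epsilon^{-1}n_k^2,\qquad \sup_a\big\||u_k(t,x+a)|\,|u_l(t,x)|\big\|_{L^2_{t,x}}\le C\,l^{5/2}n_kn_l .$$

*Proof.* Fix a small $c>0$ and take $k_0\ge1/c$. Split $u_k$ into $O(l)$ pieces $w$. Each lies in the range of one of $\Pi_\pm$, with $\pm\xi$ within an angle $c/l$ of a unit vector $e$. The corresponding kernels have bounded norm in $L^1(\langle x\rangle^{10}dx)$. Let $\tilde w$ be one of $\Pi_\pm u_l$.

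Put $w^\pm=\frac12(1\pm\alpha\cdot e)w$ and $\varrho^\pm(t,s)=\int_{x\cdot e=s}|w^\pm|^2$. Define $\tilde\varrho^\pm$ from $\tilde w$ in the same way. The charge identity gives
$$\partial_t(\varrho^++\varrho^-)+\partial_s(\varrho^+-\varrho^-)=O_{L^1_{t,s}}(n_k^2), \tag{4.8}$$
and likewise for $\tilde\varrho^\pm$ with $n_l^2$.

Let $\xi_1=\xi\cdot e$, $\xi_2=\xi\cdot e^\perp$ and $A=\xi_2\,\alpha\cdot e^\perp+\beta$. Then $A^2=\langle\xi_2\rangle^2$, and on the range of $\Pi_\pm$ we have
$$A\widehat w^+=(\xi_1\pm\langle\xi\rangle)\,\widehat w^- .$$
The multiplier $A$ acts within each line $x\cdot e=s$. There its norm on $w$ is $O(ck/l)$, and $\|A^{-1}\|\le1$. The localized multipliers $(\xi_1\pm\langle\xi\rangle)^{-1}$ for $w$, and $\xi_1\pm\langle\xi\rangle$ for $\tilde w$, have kernels of $L^1$ norm $O(1/k)$ and $O(l)$ respectively. Hence, for some probability measures $\pi_1,\pi_2$ on $\mathbb R$,
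$$\varrho^-\lesssim c^2l^{-2}\,\pi_1*\varrho^+,\qquad \tilde\varrho^+\lesssim l^2\,\pi_2*\tilde\varrho^-. \tag{4.9}$$

Take $l=1$ first. Integrate (4.8) over $s>e\cdot y(t)+a$, take the supremum in $a$, and absorb $\varrho^-$ by (4.9). This gives
$$\sup_a\int(\varrho^++\varrho^-)(t,e\cdot y(t)+a)\,dt\lesssim n_k^2 .$$
Integrating against $\langle\epsilon a\rangle^{-20}da$ proves the first estimate.

For general $l$, differentiate $\iint_{s>s'+a}(\varrho^++\varrho^-)(s)\,(\tilde\varrho^++\tilde\varrho^-)(s')\,ds\,ds'$ in time. By (4.8),
$$\Big|\iint\big(\varrho^+(t,s+a)\,\tilde\varrho^-(t,s)-\varrho^-(t,s+a)\,\tilde\varrho^+(t,s)\big)\,ds\,dt\Big|\lesssim n_k^2n_l^2 .$$
By (4.9), the second integral is at most $Cc^2$ times the supremum in $a$ of the first. So that supremum is $O(n_k^2n_l^2)$. Using (4.9) again, the integral of the product of the full densities is $O(l^2n_k^2n_l^2)$.

Bernstein's inequality on each line costs a further factor $l$. Taking square roots and summing the $O(l)$ pieces gives the second estimate. ∎

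**Proposition 4.5.** *Let $\eta$ solve (4.5) with $F=-\mathcal N(\eta)$. With a constant $C_0$ independent of $\omega$,*
$$\|\mathcal N(u)\|_{L^1H^{5/2}}\le C_0\|u\|_X^3, \tag{4.10}$$
$$\sum_kk^6n_k^2\le C_0\big(\|u(0)\|_{H^3}^2+\|\eta\|_{L^2H^3_-}\|h\|_{L^2H^3_+}+\|u\|_X^4\big), \tag{4.11}$$
$$\|\eta\|_{L^2H^3_-}^2\le C_0\Big(\|\eta\|_{L^2L^2_-}^2+\epsilon^{-1}\sum_kk^6n_k^2\Big). \tag{4.12}$$

*Proof.* Interpolation between $L^\infty L^2$ and $L^{7/3}L^{14}$ gives
$$\|u_k\|_{L^7L^{14/5}}\lesssim k^{-38/15}\|u\|_X,\qquad\|u_k\|_{L^4_{t,x}}\lesssim k^{-13/6}\|u\|_X .$$
For (4.10), put the highest frequency in $L^7L^{14/5}$ and the other two in $L^{7/3}L^{14}$, and use $\frac{38}{15}>\frac52$. Estimate (4.12) follows from Lemma 4.4.

For (4.11), the charge identity reduces matters to the second term in $n_k^2$. The source $h$ is handled by Cauchy–Schwarz. For the cubic source we must sum
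$$k^6\sup_a\iint|u_k(t,x+a)|\,|u_{k_1}||u_{k_2}||u_{k_3}|\,dx\,dt$$
over $k_1\ge k_2\ge k_3$ with $k_1\gtrsim k$.

If $k_2\ll k_1$, then $k\sim k_1$. We apply Lemma 4.4 twice and use $\sum_ll^{5/2}n_l\lesssim\|u\|_X$. If $k_2\sim k_1$, four $L^4$ bounds give $k^{6-13/6}k_1^{-13/3}k_3^{-13/6}\|u\|_X^4$, which is summable. ∎

## 5. Proof of Theorem 1.1

Fix $\omega_0\in(\omega_*,1)\setminus\mathcal E$. The objects $\epsilon,V,\mathbf L,\mathbf P,N,\Gamma$ and $\lambda_0:=\lambda_{\omega_0}$ now refer to $\omega_0$. Implicit constants may depend on $\omega_0$.

### 5.1. The refined profile

For $\omega$ near $\omega_0$ we construct
$$\Phi_{\omega,z}=\phi_\omega+z\xi^++\overline z\xi^-+\sum_{2\le j+k\le N}z^j\overline z^k\phi_{jk},\qquad\phi_{N0}=\phi_{0N}=0,$$
and a real polynomial $\tilde\lambda=\lambda_\omega+O(|z|^2)$ in $|z|^2$, such that
$$E'(\Phi)-\omega\Phi-\tilde\lambda\,(z\partial_z-\overline z\partial_{\overline z})\Phi=-z^NF^+-\overline z^NF^-+O(|z|^{N+1}). \tag{5.1}$$
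Each $\phi_{jk}$ is given by a real radial vector. It is a Schwartz function and depends smoothly on $\omega$.

The construction is by induction on $j+k$. For $j=k$ we invert $\mathsf L_+$. For $0<j-k<N$ we solve an equation for $(\phi_{jk},\overline{\phi_{kj}})$ with the operator $\mathbf L-(j-k)\lambda_\omega\Sigma$. By Proposition 2.3(ii), this operator is invertible if $j-k\ge2$. If $j-k=1$, we meet the single solvability condition by choosing a coefficient of $\tilde\lambda$, which is possible because $\|\xi^+\|_2\ne\|\xi^-\|_2$. The terms with $jk=0$ obey (3.1), so $F^\pm$ are the functions in (3.3).

Let $\Phi_{\omega,v,z}$ be the value at $t=0$ of $\mathcal B_v[e^{-i\omega t}\Phi_{\omega,ze^{-i\tilde\lambda t}}]$. Define
$$\Psi(\mathsf p)=g_be^{-i\theta}\,\Phi_{\omega,v,z}(\cdot-y),\qquad\mathsf p=(\theta,y,b,\omega,v,z),$$
for small $b,\ \omega-\omega_0,\ v,\ z$. The group $\mathcal G$ generated by translations and $SU(1,1)$ acts on $(\theta,y,b)$ and fixes $(\omega,v,z)$. All bounds below are uniform in $\theta$ and $y$.

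Let $X_0$ be the vector field
$$\dot\theta=\omega/\gamma,\qquad\dot y=v,\qquad\dot z=-i\tilde\lambda z/\gamma,$$
with the other components zero. By (5.1) and the symmetries, $E'(\Psi)-iX_0\Psi=O(|z|^N)$ in the Schwartz class centred at $y$.

Use indices $a,c$ for the ten real coordinates of $\mathsf p$. The matrix $\mathsf G_{ac}=\langle i\partial_a\Psi,\partial_c\Psi\rangle$ is invertible by Proposition 2.3(i). For a function $f(\mathsf p)$, define its Hamiltonian field $Y_f$ by $\partial_cf=Y_f^a\mathsf G_{ac}$. We regard $E,\mathcal Q,\Lambda,P$ as functions of $\mathsf p$ through $\Psi$, and put
$$X=Y_E,\qquad\mathcal R=E'(\Psi)-iX\Psi .$$
Then $X$ is $\mathcal G$-invariant, $X-X_0$ and $\mathcal R$ are $O(|z|^N)$, and $\langle\mathcal R,\partial_a\Psi\rangle=0$.

At $\theta=y=b=v=0$ and $\omega=\omega_0$ we have
$$\mathcal R=ZG^++\overline ZG^-+O(|z|^{N+1}),\qquad Z=z^N .$$
The vector $\mathbf G=(G^+,\overline{G^-})$ is orthogonal to $\mathcal T$, and $\mathbf F=-\mathbf G+\Sigma\mathbf d$ for some $\mathbf d\in\mathcal T$. In (3.3) the cross terms vanish, and the term $(\Sigma\mathbf d,\mathbf R\Sigma\mathbf d)$ is real. Hence
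$$\mathbf P\mathbf R\mathbf G=0,\qquad\operatorname{Im}\big(\mathbf G,\mathbf R(N\lambda_0+i0)\mathbf G\big)=\Gamma>0. \tag{5.2}$$

At $z=b=0$, the tangent vectors are generalized eigenvectors of the linearization around a travelling wave. The eigenvalues are $\pm\lambda_\omega/\gamma$ in the $z$ directions, and $0,\pm2\omega/\gamma$ in the others. So these two sets of directions are $\mathsf G$-orthogonal, and by $\mathcal G$-invariance this holds on all of $\{z=0\}$.

Call $f$ *flat* if its first derivatives in $z,\overline z$ vanish on $\{z=0\}$. By the orthogonality just noted, this is equivalent to the $z$ component of $Y_f$ being $O(|z|)$.

**Lemma 5.1.** *Let $\mathcal I=\big((\mathcal Q^2-|\Lambda|^2)^{1/2},P\big)$.*

(i) *The functions $E,\mathcal Q,\Lambda,P$ are flat, and $X$ annihilates them.*

(ii) *$\mathcal I$ is $\mathcal G$-invariant, and $(\mathcal I,z)$ can replace $(\omega,v,z)$ as coordinates. On $\{z=0\}$, $\Lambda=2b\sqrt{1+|b|^2}\,\mathcal Q(\phi_{\omega,v})$.*

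(iii) *Let $\mathsf e(\mathcal I)$ be the value of $E$ on $\{z=0\}$, and put $\mathcal J=E-\mathsf e(\mathcal I)$. Then $\mathcal J\sim|z|^2$. The field $Y_{\mathcal J}$ is $O(|z|)$ and has the same $z$ component as $X$.*

(iv) *There are smooth functions $\mathcal V=v+O(|z|^2)$ and $w(\mathcal I,z)=O(|z|^2)$ such that*
$$Xy=\mathcal V(\mathcal I,\mathcal J)+Xw+O(|z|^{2N}).$$

*Proof.* (i) The Hamiltonian fields of $\mathcal Q,\operatorname{Re}\Lambda,\operatorname{Im}\Lambda,P$ generate $\mathcal G$. So they have no $z$ component and they preserve $E$. The function $E$ is flat because the $z$ component of $X$ is $O(|z|)$.

(ii) The invariance is a direct computation. Along a travelling wave $\Lambda$ is both conserved and multiplied by $e^{-2i\omega t/\gamma}$, so $\Lambda(\phi_{\omega,v})=0$. This gives the formula for $\Lambda$. At $b=z=0$, the differentials of $\mathcal Q,P_1,P_2$ are independent, being rows of $\mathsf G$ up to sign. They vanish in the directions $\theta,y,b,z$. So $\partial\mathcal I/\partial(\omega,v)$ is invertible.

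(iii) The function $\mathcal J$ is flat and $\mathcal G$-invariant, it vanishes on $\{z=0\}$, and $X\mathcal J=0$. So its quadratic part is invariant under rotations of $z$, and equals $c(\mathcal I)|z|^2$. At $v=0$ we have $d\mathsf e=\omega\,d\mathcal Q$. With $\zeta=z\xi^++\overline z\xi^-$,
$$c|z|^2=\tfrac12\langle(E''(\phi_\omega)-\omega)\zeta,\zeta\rangle=\tfrac12\lambda_\omega\big(\|\xi^+\|_2^2-\|\xi^-\|_2^2\big)|z|^2 .$$
This is positive by Lemma 2.2. The statements on $Y_{\mathcal J}$ follow from $d\mathcal J=O(|z|)$ and the proof of (i).

(iv) The function $Xy=v+O(|z|^N)$ is $\mathcal G$-invariant, and $v$ is a function of $\mathcal I$ up to $O(|z|^2)$. We remove the Taylor terms $c(\mathcal I)z^j\overline z^k$ in order of increasing degree. If $j=k$, we add a multiple of $\mathcal J^j$ to $\mathcal V$. If $j\neq k$, we add a monomial to $w$, using
$$X(z^j\overline z^k)=-i(j-k)(\lambda_\omega/\gamma)\,z^j\overline z^k+O(|z|^{j+k+1}).$$
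This proves (iv). ∎

### 5.2. Bootstrap assumptions and direct estimates

Equation (1.1) is locally well posed in $H^3$, and the solution continues while this norm stays bounded. As long as $\psi$ remains near the profiles, the implicit function theorem gives a $C^1$ decomposition
$$\psi(t)=\Psi(\mathsf p(t))+u(t),\qquad\langle iu,\partial_a\Psi\rangle=0. \tag{5.3}$$
Put
$$\rho(t)=\|u(t,\cdot+y(t))\|_{H^3_-}^2+|z(t)|^{2N},$$
$$A=A(T)=\|u\|_X+\|\rho\|_{L^1(0,T)}^{1/2}+\sup_{[0,T]}\big(|b|+|\omega-\omega_0|+|v|+|z|\big).$$
The function $A(T)$ is continuous, and $A(0)\lesssim\delta$. Our bootstrap assumption is that $A$ is small. Below, $o(1)$ denotes quantities that tend to $0$ with $A$, uniformly in $T$.

Let $\mathsf r=\dot{\mathsf p}-X$ and $\mathcal N_2=\mathcal N(\Psi+u)-\mathcal N(\Psi)-\mathcal N'(\Psi)u$. Then
$$i\partial_tu=E''(\Psi)u+\mathcal R-i\,\mathsf r^a\partial_a\Psi-\mathcal N_2. \tag{5.4}$$
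Differentiate the orthogonality conditions (5.3) in $t$, and the identity $E'(\Psi)=iX\Psi+\mathcal R$ in $\mathsf p$. Combining the two gives
$$\mathsf r^a\big(\mathsf G_{ac}-\langle iu,\partial_a\partial_c\Psi\rangle\big)=\langle u,\partial_c\mathcal R\rangle-\langle\mathcal N_2,\partial_c\Psi\rangle. \tag{5.5}$$
Hence $|\mathsf r|\lesssim A\rho^{1/2}$. Contracting (5.5) with $Y_f$, we obtain
$$\frac d{dt}f(\mathsf p)=Xf-\langle u,Y_f\mathcal R\rangle+O(|Y_f|\rho). \tag{5.6}$$
If $f$ is flat, then $Y_f\mathcal R=O(|z|^N)$, so $\frac d{dt}f=Xf+O(\rho)$. By Lemma 5.1,
$$|\dot{\mathcal I}|+|\dot\Lambda|+|\dot{\mathcal J}|+\Big|\frac d{dt}(y-w)-\mathcal V\Big|\lesssim\rho, \tag{5.7}$$
and therefore
$$|b|+|\omega-\omega_0|+|v|\lesssim\delta+A^2+|z|. \tag{5.8}$$

Set $\tilde v(t)=\mathcal V(\mathcal I,\mathcal J)$ and $\tilde y(t)=y(0)+\int_0^t\tilde v$. By (5.7), $|y-\tilde y|\lesssim A^2$, and $(\theta,\tilde v,\tilde y)$ satisfies (4.1) at the frequency $\omega_0$ with $\nu\lesssim A$.

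Put $\eta=e^{i\theta}u(t,\cdot+\tilde y)$. By (5.4), $\eta$ solves (4.5) with $F=-\mathcal N(\eta)$ and
$$h=V\eta+ZG^++\overline ZG^-+O_{H^3_+}(A\rho^{1/2}). \tag{5.9}$$
The conditions (5.3) give
$$\|\mathbf P\boldsymbol\eta\|_{L^2_-}\lesssim A\rho^{1/2}. \tag{5.10}$$

### 5.3. Refined estimates and proof of Theorem 1.1

**Proposition 5.2.** *If $A$ is small, then $A\lesssim\delta+o(1)A$.*

*Proof.* *Step 1: local decay.* Let $\eta^\sharp$ solve (4.5) with the same data and the same $F$ as $\eta$, but with the absorbing source
$$h^\sharp=-i\langle\nabla\rangle^{-1}\langle\epsilon x\rangle^{-20}\langle\nabla\rangle\eta^\sharp .$$
The charge identity for $\langle\nabla\rangle\eta^\sharp$ and (4.10) give
$$\|\eta^\sharp\|_{L^2H^1_-}+\|h^\sharp\|_{L^2H^1_+}\lesssim\delta+A^3 .$$
Apply Proposition 4.3 to $\eta-\eta^\sharp$, and use (5.9). We obtain $\eta'$ with $\eta'(0)=0$ and
$$i\Sigma\partial_t\boldsymbol\eta'=\mathbf L\boldsymbol\eta'+Z\mathbf G+\overline Z\mathbf G'+\mathbf f,\qquad\mathbf G'=(G^-,\overline{G^+}),$$
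where
$$\|\eta'-\eta\|_{L^2L^2_-}+\|\mathbf f\|_{L^2L^2_+}\lesssim\delta+o(1)A .$$

Extend the sources by zero outside $[0,T]$, and write $\widehat f(\tau)=\int e^{i\tau t}f\,dt$. Let $\mathcal M$ be the multiplier with symbol $-(1-\mathbf P)\mathbf R(\tau+i0)$. By Proposition 2.3(iii) and the Paley–Wiener theorem, $\mathcal M$ is bounded from $L^2L^2_+$ to $L^2L^2_-$, and it maps the total source to $(1-\mathbf P)\boldsymbol\eta'$. Together with (5.10), this yields
$$\big\|\boldsymbol\eta-\mathcal M[Z\mathbf G+\overline Z\mathbf G']\big\|_{L^2L^2_-}\lesssim\delta+o(1)A. \tag{5.11}$$

*Step 2: damping of the internal mode.* By (5.6) and Lemma 5.1(iii),
$$\dot{\mathcal J}=N\lambda_0\,\big\langle\eta,\,iZG^+-i\overline ZG^-\big\rangle+O(A\rho)=N\lambda_0\operatorname{Im}\big(\overline Z\,(\mathbf G,\boldsymbol\eta)\big)+O(A\rho). \tag{5.12}$$
The equation for $z$ gives $\|(\partial_t+iN\lambda_0)Z\|_{L^2(0,T)}\lesssim A^2$. Also $|Z(0)|+|Z(T)|\lesssim A^2$. Integrating by parts in $\widehat Z$, we find
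$$\int_{|\tau-N\lambda_0|>A^{1/2}}|\widehat Z|^2\,d\tau\lesssim A^3 .$$
So $\widehat Z$ concentrates at $N\lambda_0$, and the transform of $\overline Z$ concentrates at $-N\lambda_0$. The symbol of $\mathcal M$ is bounded, and it is continuous at $N\lambda_0$ by Proposition 2.3(iv). Plancherel's theorem and (5.2) therefore give
$$\operatorname{Im}\int_0^T\overline Z\,\big(\mathbf G,\mathcal M[Z\mathbf G+\overline Z\mathbf G']\big)\,dt=-\Gamma\|Z\|_{L^2}^2+o(1)A^2 .$$
Integrate (5.12) and use (5.11):
$$\mathcal J(T)+N\lambda_0\Gamma\|Z\|_{L^2}^2\le C\delta^2+C\delta\|Z\|_{L^2}+o(1)A^2 .$$
The same inequality holds at every earlier time. Since $\mathcal J\sim|z|^2$ and $\Gamma>0$, it follows with (5.11) that
$$\sup_{[0,T]}|z|+\|Z\|_{L^2}+\|\eta\|_{L^2L^2_-}\lesssim\delta+o(1)A. \tag{5.13}$$

*Step 3: top order.* By (2.2), $\|V\|_{H^3_-\to H^3_+}\le C_1\epsilon^2$, with $C_1$ independent of $\omega_0$. Insert (4.11) and (5.9) into (4.12), and use (5.13). This gives
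$$\|\eta\|_{L^2H^3_-}^2\le\big(C_0^2C_1\epsilon+\tfrac14\big)\|\eta\|_{L^2H^3_-}^2+C\big(\delta+o(1)A\big)^2 .$$
We take $\omega_*$ so close to $1$ that $C_0^2C_1\epsilon\le\frac14$. Then, by (5.9),
$$\|\eta\|_{L^2H^3_-}+\|h\|_{L^2H^3_+}\lesssim\delta+o(1)A .$$
Now (4.10), (4.11) and Proposition 4.2 give the same bound for $\|u\|_X$. The remaining terms of $A$ are controlled by (5.8) and (5.13). ∎

*Proof of Theorem 1.1.* For small $\delta$, Proposition 5.2 and continuity give $A(T)\lesssim\delta$ for as long as the decomposition (5.3) exists. This bound keeps $\psi$ within $O(\delta)$ of $e^{-i\theta}\phi_{\omega_0}(\cdot-y)$ in $H^3$. Hence neither the solution nor the decomposition can break down, and the bound holds for all $T$. ∎

## 6. Scattering around the solitary wave

*Proof of Theorem 1.2.* We now know that $A(\infty)\lesssim\delta$. By Proposition 4.2, $e^{itD}u(t)$ has finite $2$-variation in $H^{5/2}$ on $[0,\infty)$. So it converges in $H^{5/2}$ to some $\psi_+$. Since
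$$\sum_kk^6\|u_k\|_{L^\infty L^2}^2\lesssim\delta^2,$$
the high frequencies are uniformly small in $H^3$. The convergence therefore holds in $H^3$, and $\|\psi_+\|_{H^3}\lesssim\delta$.

The function $Z=z^N$ is square integrable and has bounded derivative, so $z(t)\to0$. By (5.7), $\mathcal I$ and $\Lambda$ converge. Lemma 5.1(ii) then shows that $(b,\omega,v)$ converges to some $(b_+,\omega_+,v_+)$ within $O(\delta)$ of $(0,\omega_0,0)$. Consequently
$$\big\|\Psi(\mathsf p(t))-g_{b_+}e^{-i\theta(t)}\phi_{\omega_+,v_+}(\cdot-y(t))\big\|_{H^3}\to0 .$$
Together with (5.3), this is the stated expansion.

Finally, $\|e^{-itD}\psi_+\|_{L^\infty}\to0$, by the dispersive estimate and density. So $\|u(t)\|_{L^\infty}\to0$, and (5.5) gives $\mathsf r\to0$. Since also $X-X_0\to0$, we conclude that $\dot\theta\to\omega_+\sqrt{1-|v_+|^2}$ and $\dot y\to v_+$. ∎
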